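\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[all]{xy}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{condition}[thm]{Condition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\BE}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Loc}{\mathscr{L}}
\newcommand{\Ch}{\mathbf{Ch}}
\newcommand{\rN}{\widetilde{N}}
\newcommand{\coend}{\mathrm{CoEnd}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}

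\begin{document}

\title[Coalgebras over the Barratt-Eccles operad]{Coalgebras over the
Barratt-Eccles operad and Quillen's theorem in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that the Barratt-Eccles chain operad is obtained from the
associative operad by freely adjoining generators. It follows that, over any
commutative ring, strict Barratt-Eccles coalgebras in dimensions $\ge2$ have
the same homotopy theory as homotopy coherent $E_\infty$-coalgebras. Over a
separably closed field of characteristic $p$, those with solvable homology are
equivalent to the simply connected $p$-complete spaces. We also show that
quasi-isomorphic $E_\infty$-operads can have inequivalent simply connected
coalgebras, and that no $E_\infty$-operad makes the integral chain functor full.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

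The homotopy theory of \emph{algebras} over a $\Sigma$-cofibrant operad depends
only on the operad's quasi-isomorphism type (see \cite{Hinich} and \cite{BM}).
Much less is known about coalgebras. In \cite{Quillen}, Quillen proved that
simply connected rational homotopy theory is equivalent to a homotopy theory of
cocommutative coalgebras. J.~R.~Smith asked how far this extends to the
integers, and to that end constructed model structures on coalgebras over a
class of operads in \cite{Smith}. For topology, the main member of this class is
the Barratt-Eccles operad $\BE$, which acts on the chains of every simplicial
set by explicit formulas \cite{BF}. Le~Grignou and Lejay developed a general
theory of such coalgebras in \cite{LL}.

The connection with spaces has since been made in a different setting.
Mandell's theorem \cite{Mandell1} on $p$-complete spaces of finite type was
dualized by Bachmann and Burklund in \cite{BB}. Their version needs no
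finiteness assumption, but its coalgebras are homotopy coherent ones. Petersen,
Roca i Lucio and Yalin showed in \cite{PRY} that, over a field, homotopy
coherent coalgebras are modeled by strict coalgebras over a \emph{cofibrant}
operad. To obtain a point-set model for spaces they replace $\BE$ by its
bar-cobar resolution. They also explain why such a rectification theorem is not
to be expected for non-cofibrant operads, except when connectivity allows one to
use Koszul duality. For $\BE$, no amount of connectivity makes coalgebras
conilpotent: the cup-$n$ coproduct sends the fundamental chain $c$ of the
$n$-sphere to $\pm c\otimes c$.

Our paper identifies the homotopy theory of coalgebras over $\BE$ itself. The
results are:
\begin{enumerate}
\item The only relation in $\BE$ is the associativity of the product. Thus the
inclusion of the associative operad in $\BE$ is a \emph{cofibration}, and so are
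the inclusions between the stages of the little cubes filtration
(theorem~\ref{thm:free}).
\item Over any commutative ring, a strict $\BE$-coalgebra is, up to homotopy,
an $E_\infty$-coalgebra together with a strictly coassociative model of its
underlying $A_\infty$-coalgebra (corollary~\ref{cor:pullback}). In dimensions
$\ge2$ the second datum is superfluous, and strict $\BE$-coalgebras are
\emph{equivalent} to $E_\infty$-coalgebras (theorem~\ref{thm:rect}). The same
holds for $E_n$.
\item Quillen's theorem holds for strict $\BE$-coalgebras in characteristic $p$,
with no finiteness assumption. Simply connected $p$-complete spaces are
equivalent to the $\BE$-coalgebras over $\overline{\F}_p$ that lie in dimensions
$\ge2$ and whose homology is spanned by Frobenius-fixed classes
(theorem~\ref{thm:padic}). This step uses \cite{BB} and \cite{PRY}.
\item Quillen's theorem does not hold in this form over $\Z$. Whichever
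$E_\infty$-operad acts on integral chains, the chain functor fails to be full on
homotopy categories. It fails even for the operad of all natural operations
(theorem~\ref{thm:notfull}).
\end{enumerate}

Statement 2 is not a formal property of $E_\infty$-operads. In
example~\ref{ex:exotic} we give an $E_\infty$-operad over $\Q$, in the class
considered by Smith, for which it is false. For the same reason, statement~4
does not follow from Mandell's theorem \cite{Mandell2} that the integral
\emph{cochain} functor is not full. Strict coalgebras can be more rigid than
algebras. Indeed, Stelzer \cite{Stelzer}, extending work of Goerss
\cite{Goerss}, obtains a fully faithful integral chain functor with values in a
restricted class of simplicial coalgebras.

In \S~\ref{sec:notation}, we fix our conventions for operads, coalgebras and
their weak equivalences.

In \S~\ref{sec:free}, we find generators and relations for $\BE$. We encode a
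simplex of $\BE$ as a word, so that composition becomes a shuffle product, and
we read off its factorization from the Lyndon factorization of the word. Proving
freeness by means of leading terms is a familiar method (see \cite{Dotsenko}),
and our factorization is modeled on the decomposition of a permutation into
simple permutations in \cite{AA}.

In \S~\ref{sec:coalg}, we turn to coalgebras. Section~\ref{sub:general} shows
that a pushout of operads along a cofibration gives a pullback of homotopy
theories. This extends the induction on cells in \cite{PRY} to a base operad
that need not be cofibrant. Section~\ref{sub:bounded} treats coalgebras in
dimensions $\ge2$, and section~\ref{sub:spaces} applies this to spaces.

In \S~\ref{sec:examples}, we construct the two counterexamples.

In appendix~\ref{sec:cat}, we collect the facts about localizations that we use.

\section{Notation and conventions}\label{sec:notation}

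The ground ring $R$ is an arbitrary commutative ring unless we say otherwise.
Differentials lower dimension, and signs follow the Koszul rule.

Our operads are symmetric operads $\cV$ of chain-complexes with $\cV(0)=0$. They
form a model category whose weak equivalences are the quasi-isomorphisms and
whose fibrations are the surjections; see \cite{Hinich} and its erratum. The
initial object is the \emph{trivial operad}, which is $R$ in arity $1$.

\begin{defn}
A morphism of operads is a \emph{cell extension} if it is a transfinite
composite of morphisms of the following kind. One freely adjoins a generator $g$
of arity $r\ge2$ and dimension $\ge0$, spanning a free $RS_r$-module, with
$\partial g$ a cycle that is already present.
\end{defn}

\begin{rem*}
Cell extensions are cofibrations.
\end{rem*}

\begin{defn}
The \emph{coendomorphism operad} of a chain-complex $C$ has components
$\coend(C)(r)=\Hom(C,C^{\otimes r})$ for $r\ge1$. A \emph{$\cV$-coalgebra} is a
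chain-complex $C$ with a morphism $\cV\to\coend(C)$. If $D_1,\dots,D_m$ are
subcomplexes of $C$ that are degreewise direct summands, then
$\coend(C;D_1,\dots,D_m)$ is the suboperad of maps that carry each $D_i$ into
$D_i^{\otimes r}$.
\end{defn}

\begin{rem*}
These coalgebras have no counit. They play the part of the kernels
$\lceil C\rceil$ of the augmentations in \cite{Smith}. No conilpotence is
assumed.
\end{rem*}

\begin{example}\label{ex:BE}
Write $[r]=\{1,\dots,r\}$. The component $\BE(r)$ of the \emph{Barratt-Eccles
operad} has as basis in dimension $d$ the \emph{simplices}
$(\sigma_0,\dots,\sigma_d)$, where the $\sigma_i$ are linear orders on $[r]$ and
$\sigma_{i-1}\ne\sigma_i$. The differential is the simplicial one. Composition
is given by
\begin{equation}\label{eq:comp}
(\rho_0,\dots,\rho_d)\circ_k(\tau_0,\dots,\tau_e)=
\sum\pm(\rho_{a_0}\circ_k\tau_{b_0},\dots,\rho_{a_{d+e}}\circ_k\tau_{b_{d+e}}).
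\end{equation}
Here $\rho\circ_k\tau$ is the order obtained by substituting $\tau$ for the
element $k$ of $\rho$. The sum runs over the lattice paths $(a_i,b_i)$ from
$(0,0)$ to $(d,e)$ with steps $(1,0)$ and $(0,1)$.

The suboperad $F_n\BE$ is spanned by the simplices along which no pair of
elements changes its order $n$ or more times. We put $F_\infty\BE=\BE$. The
operad $F_n\BE$ is weakly equivalent to the chains on little $n$-cubes, and
$F_1\BE$ is the associative operad, which we denote $\BE_0$ as in \cite{Smith}.
The reduced normalized chains $\rN X$ of a pointed simplicial set form a natural
$\BE$-coalgebra. See \cite{BF} for all of this.
\end{example}

We need the following part of Smith's hypotheses:

\begin{condition}\label{cond}
There is a morphism of operads $\delta\colon\cV\to\cV\otimes\BE$ that is a
section of the projection $\cV\otimes\BE\to\cV$ given by the augmentations
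$\BE(r)\to R$.
\end{condition}

\begin{rem*}
Each $F_n\BE$ satisfies this, by means of the Alexander-Whitney diagonal. The
projection is a trivial fibration, so lifting shows that the condition passes
from the source of a cofibration to its target. In particular, it holds for
cofibrant operads.
\end{rem*}

\begin{defn}\label{def:loc}
Fix a class of $R$-modules closed under finite direct sums and direct summands,
and a bound $c\ge-\infty$. Let $\Ch$ consist of the chain-complexes of such
modules that vanish below dimension $c$. A morphism of $\cV$-coalgebras in $\Ch$
is
\begin{enumerate}
\item a \emph{weak equivalence} if it is a chain-homotopy equivalence of
underlying complexes,
\item a \emph{cofibration} if it is a degreewise split injection.
\end{enumerate}
We write $\Loc(\cV)$ for the $\infty$-category obtained by inverting the weak
equivalences. When $\Ch$ is the category $\Ch_2$ of complexes of projective
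modules in dimensions $\ge2$, we write $\Loc_2(\cV)$.
\end{defn}

\begin{rem*}
These are the weak equivalences and cofibrations of \cite{Smith}, where $\Ch$
consists of the unbounded complexes of nearly free modules. We will not use the
fibrations. Over a field, and in $\Ch_2$ over any ring, the weak equivalences
are the quasi-isomorphisms. A cofibration is a weak equivalence exactly when its
cokernel is contractible.
\end{rem*}

\begin{prop}\label{prop:cofcat}
If $\cV$ satisfies condition~\ref{cond}, the $\cV$-coalgebras in $\Ch$ form a
category of cofibrant objects. A morphism becomes an equivalence in $\Loc(\cV)$
only if it is a weak equivalence. For a morphism $\cV'\to\cV$ between such
operads, the restriction functor $\Loc(\cV)\to\Loc(\cV')$ preserves finite
colimits and reflects equivalences.
\end{prop}

\begin{proof}
Pushouts along cofibrations are formed in chain-complexes, and they preserve
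cofibrations and their cokernels. The chain-complex $I$ of the $1$-simplex is an
$\BE$-coalgebra, so $\delta$ makes $C\otimes I$ a $\cV$-coalgebra, and
$C\oplus C\to C\otimes I\to C$ is a cylinder. This proves the first statement.
For the second, map $\Loc(\cV)$ to the homotopy category of complexes. The third
follows from the second and theorem~\ref{thm:cisinski}.
\end{proof}

\section{Generators and relations for the Barratt-Eccles operad}\label{sec:free}

\subsection{Description of the generators}

Call a simplex $(\sigma_0,\dots,\sigma_d)$ \emph{normal} if $\sigma_0$ is the
usual order on $[r]$. Let $X(r)$ be the set of normal simplices. It is a basis
of $\BE(r)$ over $RS_r$, and a composite of normal simplices is a combination of
normal simplices. So, if we forget the differential, $\BE$ is the
symmetrization of a non-symmetric graded operad $RX$.

\begin{defn}
A \emph{letter} on $[r]$ is a nonempty set of two-element subsets of $[r]$. The
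\emph{word} of a normal simplex $(\sigma_0,\dots,\sigma_d)$ is $D_1\cdots D_d$,
where $D_i$ is the set of pairs that $\sigma_{i-1}$ and $\sigma_i$ order
differently.

Order the pairs $\{a<b\}$ lexicographically. For distinct letters, put $D<D'$ if
the least pair in their symmetric difference lies in $D'$. Order words
lexicographically.
\end{defn}

A normal simplex is determined by its word, and we will identify the two.

Recall that a \emph{Lyndon word} is a nonempty word that is strictly smaller
than each of its proper rotations. We use two classical facts; see
\cite{Radford} and \cite[Theorems 5.1 and 6.1]{Reutenauer}.
\begin{description}
\item[L~1] Every word is uniquely a concatenation $\ell_1\cdots\ell_m$ of Lyndon
words with $\ell_1\ge\dots\ge\ell_m$. We call the $\ell_i$ its \emph{factors}.
\item[L~2] This concatenation is the largest word that can be obtained by
shuffling $\ell_1,\dots,\ell_m$.
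\end{description}

\begin{defn}
Let $B=\{k,\dots,k+s-1\}$ be an interval in $[r]$. Identify $B$ with $[s]$, and
identify the quotient $[r]/B$, in which $B$ is collapsed to a point, with
$[r-s+1]$.
\begin{enumerate}
\item A letter on $B$ is also a letter on $[r]$. Such letters are
\emph{$B$-inner}.
\item A letter $D$ on $[r]/B$ gives a letter on $[r]$, consisting of all pairs
whose image is a pair in $D$. Such letters are \emph{$B$-outer}.
\end{enumerate}
We say that $B$ \emph{splits} $x\in X(r)$ if each factor of $x$ consists
entirely of $B$-inner letters or entirely of $B$-outer letters. We call $x$
\emph{irreducible} if $r\ge2$ and no interval with $1<|B|<r$ splits it.
\end{defn}

\begin{rem*}
Every normal simplex of arity $2$ is irreducible. These are the cup-$i$
operations. We write $\mu$ for the one of dimension $0$, which is the only
irreducible simplex of that dimension. In arity $3$ and dimension $1$ the only
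irreducible simplex is $(123,321)$.
\end{rem*}

The main result of this section is:

\begin{thm}\label{thm:free}
Let $1\le n\le\infty$. As a graded operad, $F_n\BE$ is generated by the
irreducible simplices it contains, each spanning a free module over its
symmetric group, subject to the single relation
\[
\mu\circ_1\mu=\mu\circ_2\mu.
\]
Consequently $F_m\BE\to F_n\BE$ is a cell extension for $1\le m\le n$. In
particular, $\BE_0\to\BE$ is a cofibration.
\end{thm}

\subsection{Leading terms}

Fix an interval $B=\{k,\dots,k+s-1\}\subseteq[r]$. The two maps that turn
letters on $B$ and on $[r]/B$ into letters on $[r]$ have disjoint images, and
both are strictly increasing. For the first map this is clear. For the second,
the least pair lying over a pair of $[r]/B$ is obtained by replacing the
collapsed point by $k$, and this preserves the order of pairs. So both maps
preserve Lyndon words and factorizations. We leave them out of the notation.

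Let $y\in X(r-s+1)$ and $z\in X(s)$. Each step of a path in \eqref{eq:comp}
contributes the next letter of $y$ or the next letter of $z$. Hence
$y\circ_kz$ is a signed sum of the shuffles of the words $y$ and $z$. These
shuffles are distinct, because the two words have no letter in common.

\begin{defn}
Let $y*_kz$ be the concatenation of all factors of $y$ and of $z$ in
non-increasing order.
\end{defn}

This is a shuffle of $y$ and $z$, so it is a normal simplex.

\begin{lem}\label{lem:star}
\leavevmode
\begin{enumerate}
\item The operations $*_k$ make $X$ a non-symmetric operad of sets.
\item We have $y\circ_kz=\pm\,y*_kz+(\text{smaller simplices})$. Suppose that
$y'\le y$ and $z'\le z$ have the same dimensions as $y$ and $z$, and that
$(y',z')\ne(y,z)$. Then every term of $y'\circ_kz'$ is smaller than $y*_kz$.
\item The interval $B$ splits $x$ if and only if $x=y*_kz$ for some
$y\in X(r-s+1)$ and $z\in X(s)$. These are then unique.
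\end{enumerate}
\end{lem}

\begin{proof}
By L~1, a word is determined by the multiset of its factors, and $*_k$ takes the
union of two such multisets. In each operad identity, the two sides transport
the letters of each of the three simplices to $[r]$ in the same way. This proves
statement 1.

A shuffle of $y$ and $z$ is a shuffle of their factors, so L~2 gives the first
claim of statement~2. For the second, a shuffle of $y'$ and $z'$ is strictly
smaller than the shuffle of $y$ and $z$ along the same path.

In statement 3, it is clear that $B$ splits $y*_kz$, and that $y$ and $z$ are
the outer and inner subwords. Conversely, suppose that $B$ splits
$x=(\sigma_0,\dots,\sigma_d)$, and that $\sigma_{i-1}=\rho\circ_k\tau$, as is
the case for $i=1$. If $D_i$ is inner, only pairs within $B$ change their order,
so $\sigma_i=\rho\circ_k\tau'$ for some order $\tau'$. If $D_i$ is outer, the
order within $B$ is unchanged and each element outside $B$ lies on one side of
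all of $B$. So $\sigma_i=\rho'\circ_k\tau$ for some $\rho'$. By induction, the
outer and inner subwords of $x$ are normal simplices $y$ and $z$. By L~1 their
factors are the outer and inner factors of $x$. Hence $x=y*_kz$.
\end{proof}

\begin{lem}\label{lem:overlap}
Let $J_1<J_2<J_3$ be adjacent nonempty intervals in $[r]$. Suppose that
$B=J_1\cup J_2$ and $B'=J_2\cup J_3$ both split $x$. Then, in the operad
$(X,*)$,
\[
x=y*_k\mu(\mu(z_1,z_2),z_3)=y*_k\mu(z_1,\mu(z_2,z_3)),
\]
where $k=\min J_1$ and $z_i$ is a normal simplex on $J_i$.
\end{lem}

\begin{proof}
Put $U=B\cup B'$. Each factor of $x$ has one of four types, according to whether
it is inner or outer for $B$ and for $B'$. Let $D$ be one of its letters, and
let $a_i$ denote an element of $J_i$.
\begin{enumerate}
\item If $D$ is inner for both, it is $J_2$-inner.
\item Suppose $D$ is $B$-inner and $B'$-outer. It has no pair within $J_2$. If
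it contained a pair $\{a_1,a_2\}$, it would also contain $\{a_1,a_3\}$, which is
not within $B$. So $D$ is $J_1$-inner.
\item If $D$ is $B$-outer and $B'$-inner, it is $J_3$-inner by symmetry.
\item Suppose $D$ is outer for both. It has no pair within $B$ or $B'$. If it
contained a pair $\{a_1,a_3\}$, it would also contain $\{a_2,a_3\}$. So it has
no pair within $U$. For $a\notin U$, whether $\{a,b\}$ lies in $D$ is
independent of $b\in B$ and of $b\in B'$, hence of $b\in U$. So $D$ is
$U$-outer.
\end{enumerate}
Thus $U$ splits $x$, say $x=y*_kx'$, and each factor of $x'$ is inner for one of
the $J_i$. A letter that is inner for one $J_i$ is outer for the other two. By
lemma~\ref{lem:star}, we can split $J_1$, $J_2$ and $J_3$ off $x'$ in turn. What
remains is the empty word on $[3]$, which equals both $\mu*_1\mu$ and
$\mu*_2\mu$.
\end{proof}

\subsection{Proof of theorem~\ref{thm:free}}

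Let $T$ be the non-symmetric operad of sets generated by the irreducible
simplices, subject to $\mu\circ_1\mu=\mu\circ_2\mu$. There is an evident
morphism $\phi\colon T\to(X,*)$.

\begin{lem}\label{lem:setfree}
The morphism $\phi$ is an isomorphism.
\end{lem}

\begin{proof}
This is clear in arity $1$. Let $r\ge2$, assume the claim in arities below $r$,
and write $\bar y=\phi^{-1}(y)$ in those arities. Let $x\in X(r)$. For each
interval $B$ with $1<|B|<r$ that splits $x$, write $x=y*_kz$ and put
\[
t_B=\bar y\circ_k\bar z\in\phi^{-1}(x).
\]
Every element of $T(r)$ is a generator or a composite of two elements of lower
arity. By statement~3 of lemma~\ref{lem:star}, an irreducible $x$ therefore has
exactly one preimage, and the preimages of any other $x$ are the elements $t_B$.
It remains to see that $t_B=t_{B'}$ for any two such intervals.

Suppose $B$ and $B'$ are disjoint. Each factor of $x$ is $B$-inner, $B'$-inner,
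or outer for both. So $x$ is obtained by inserting simplices $z$ and $z'$ at two
different inputs of a simplex $y$. Both $t_B$ and $t_{B'}$ equal the
corresponding composite of $\bar y$, $\bar z$ and $\bar z'$.

Suppose $B'\subset B$. Each factor is $B$-outer, or $B'$-inner, or $B$-inner and
$B'$-outer. So $x=y*_k(z*_jz')$ with $z'$ a simplex on $B'$. Both $t_B$ and
$t_{B'}$ equal $\bar y\circ_k(\bar z\circ_j\bar z')$.

Up to interchanging $B$ and $B'$, the remaining case is that of
lemma~\ref{lem:overlap}. Then
\[
t_B=\bar y\circ_k\mu(\mu(\bar z_1,\bar z_2),\bar z_3),\qquad
t_{B'}=\bar y\circ_k\mu(\bar z_1,\mu(\bar z_2,\bar z_3)),
\]
and these are equal by the relation imposed on $\mu$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:free}]
The non-symmetric graded operad with the stated generators and relation has $T$
as a basis, up to choices of sign. Let $\psi$ be its morphism to $RX$.
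Statement~2 of lemma~\ref{lem:star} gives, by induction on arity,
\[
\psi(t)=\pm\phi(t)+(\text{smaller simplices}).
\]
There are finitely many simplices of each arity and dimension, so
lemma~\ref{lem:setfree} shows that $\psi$ is an isomorphism.

A simplex lies in $F_n\BE$ when each pair occurs in fewer than $n$ of its
letters. So $y*_kz$ lies in $F_n\BE$ if and only if $y$ and $z$ do. Hence $\phi$
and $\psi$ restrict to isomorphisms on the suboperads generated by the
irreducible simplices of $F_n\BE$, with images the normal simplices of $F_n\BE$
and their span. Symmetrizing gives the presentation.

Finally, adjoin the irreducible simplices of $F_n\BE$ that are not in $F_m\BE$
in order of arity, and within one arity in order of dimension. The boundary of a
generator involves only generators of lower arity, or of the same arity and
lower dimension. So this is a cell extension.
\end{proof}

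\section{Homotopy theories of coalgebras}\label{sec:coalg}

\subsection{The general case}\label{sub:general}

In this subsection, $\Ch$ is any category as in definition~\ref{def:loc}. We
begin with a relative form of homotopy transfer. The use of relative
coendomorphism operads for this purpose follows \cite[\S~3]{BM}.

\begin{lem}\label{lem:transfer}
Let $\cA\to\cQ$ be a cofibration of operads. Suppose given cofibrations of
$\cA$-coalgebras
\[
C\to Y_1,\qquad C\to Y_2,\qquad Y_1\sqcup_CY_2\to M
\]
such that $Y_1\to M$ and $Y_2\to M$ are weak equivalences. Suppose the structure
of $Y_2$ is extended to a $\cQ$-coalgebra structure for which $C$ is a
sub-coalgebra. Then the structure of $M$ extends to a $\cQ$-coalgebra structure
that restricts to the given one on $Y_2$, and for which $Y_1$ is a
sub-coalgebra.
\end{lem}

\begin{proof}
We need the dotted arrow in
\[
\xymatrix{\cA\ar[r]\ar[d]&\coend(M;C,Y_1,Y_2)\ar[d]^{\pi}\\
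\cQ\ar[r]\ar@{.>}[ur]&\coend(Y_2;C)}
\]
where $\pi$ is restriction. It suffices to show that $\pi$ is a trivial
fibration.

As a graded module, $M=C\oplus K_1\oplus K_2\oplus K_3$ with $Y_i=C\oplus K_i$.
Extending maps by zero on $K_1\oplus K_3$ shows that $\pi$ is surjective. Its
kernel in arity $r$ is the kernel of the surjection
\[
\Hom(M/Y_2,\,M^{\otimes r})\to\Hom(Y_1/C,\,M^{\otimes r}/Y_1^{\otimes r}).
\]
The complexes $M/Y_2$ and $M^{\otimes r}/Y_1^{\otimes r}$ are contractible. So
both sides are acyclic, and so is the kernel.
\end{proof}

\begin{thm}\label{thm:pullback}
Let $\cA\to\cB$ be a morphism between operads satisfying condition~\ref{cond},
let $\cA\to\cQ$ be a cofibration, and let $\cP=\cB\sqcup_{\cA}\cQ$. Then
restriction gives an equivalence
\[
\Phi\colon\Loc(\cP)\to\Loc(\cB)\times_{\Loc(\cA)}\Loc(\cQ),
\]
where the pullback is that of $\infty$-categories.
\end{thm}

\begin{proof}
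All four operads satisfy condition~\ref{cond}. By
proposition~\ref{prop:cofcat}, the target has finite colimits, and $\Phi$
preserves them and reflects equivalences. By lemma~\ref{lem:approx}, it suffices
to show that every object under $\Phi(C)$ comes from an object under $C$, for
each $\cP$-coalgebra $C$.

By theorem~\ref{thm:cisinski}, an object under $\Phi(C)$ is represented by
\begin{enumerate}
\item a cofibration $C\to Y_1$ of $\cB$-coalgebras,
\item a cofibration $C\to Y_2$ of $\cQ$-coalgebras,
\item weak equivalences $Y_1\to M\leftarrow Y_2$ of $\cA$-coalgebras under $C$.
\end{enumerate}
After factoring $Y_1\sqcup_CY_2\to M$ as a cofibration followed by a weak
equivalence, we may assume that it is a cofibration.

Apply lemma~\ref{lem:transfer}. The complex $Y_1$ now has a $\cB$-structure and
a $\cQ$-structure that agree on $\cA$. So it is a $\cP$-coalgebra, and
$C\to Y_1$ is a morphism of $\cP$-coalgebras. The maps in item~3 have become
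weak equivalences of $\cQ$-coalgebras under $C$. Together with the identity of
$Y_1$ as a $\cB$-coalgebra, they identify the given object with $\Phi(Y_1)$
under $\Phi(C)$.
\end{proof}

Let $A_\infty$ be Stasheff's operad. It is a cell extension of the trivial
operad with one generator of dimension $r-2$ in each arity $r\ge2$, and it comes
with a trivial fibration $A_\infty\to\BE_0$.

\begin{lem}\label{lem:lift}
Let $\BE_0\to\cP$ be a cell extension. There is a cell extension
$A_\infty\to\cQ$ such that $\cP=\BE_0\sqcup_{A_\infty}\cQ$ and $\cQ\to\cP$ is a
trivial fibration.
\end{lem}

\begin{proof}
We lift the cells one at a time, taking unions at limit stages. Suppose that
$\cQ'\to\cP'$ is a trivial fibration and that $g$ is the next cell to be
attached to $\cP'$. The cycle $\partial g$ lifts to a cycle of $\cQ'$, and we
attach a cell to $\cQ'$ along this lift. The resulting morphism $\cQ''\to\cP''$
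is surjective, and $\cP''=\cP'\sqcup_{\cQ'}\cQ''$.

Filter both operads by the number of occurrences of $g$. The filtration is
finite in each arity. Its quotients are direct sums, indexed by trees with
labeled leaves, of shifted tensor products of components of $\cQ'$ or $\cP'$. No
coinvariants occur, since these trees have no automorphisms. The components are
non-negatively graded complexes of free modules, so the induced maps of tensor
products are quasi-isomorphisms. Hence $\cQ''\to\cP''$ is one too.
\end{proof}

Theorems~\ref{thm:free} and \ref{thm:pullback} and lemma~\ref{lem:lift} give:

\begin{cor}\label{cor:pullback}
For $1\le n\le\infty$, there is a cofibrant resolution $\cQ_n\to F_n\BE$, with
$\cQ_n$ containing $A_\infty$, such that
\[
\xymatrix{\Loc(F_n\BE)\ar[r]\ar[d]&\Loc(\cQ_n)\ar[d]\\
\Loc(\BE_0)\ar[r]&\Loc(A_\infty)}
\]
is a pullback of $\infty$-categories.
\end{cor}

\begin{rem*}
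This holds for unbounded complexes, over any ring. Whatever difference there is
between strict and homotopy coherent coalgebras comes from coassociativity
alone.
\end{rem*}

\subsection{The bounded case}\label{sub:bounded}

We now work in $\Ch_2$. Here the coassociative part of the structure \emph{is}
conilpotent, and classical bar-cobar duality applies to it.

\begin{lem}\label{lem:ass}
The restriction functor $\Loc_2(\BE_0)\to\Loc_2(A_\infty)$ is an equivalence.
\end{lem}

\begin{proof}
Let $Y\in\Ch_2$. A map $Y_d\to(Y^{\otimes r})_{d+r-2}$ vanishes when $r>d-2$. So
an $A_\infty$-coalgebra structure on $Y$ is the same as a differential on the
augmented tensor algebra $\Omega Y=T(s^{-1}Y)$ whose linear part is that of
$s^{-1}Y$. Morphisms of coalgebras correspond to the morphisms of differential
algebras that are induced by linear maps of generators.

We verify the hypothesis of lemma~\ref{lem:approx}. Let $C$ be strictly
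coassociative and let $C\to Y$ be a cofibration of $A_\infty$-coalgebras. Let
$Y'\in\Ch_2$ be the positive-dimensional part of the bar construction of
$\Omega Y$. It is strictly coassociative. The inclusion $\Omega C\to\Omega Y$ is
adjoint to a morphism $C\to Y'$ of coassociative coalgebras. This is a
cofibration, since projection to $Y$ recovers $C\to Y$. The counit
$\Omega Y'\to\Omega Y$ is a morphism under $\Omega C$, and it is a
quasi-isomorphism by \cite[II.4]{HMS}.

The counit and the identity define a surjection
\[
\Omega(Y'\sqcup_CY)=\Omega Y'\sqcup_{\Omega C}\Omega Y\to\Omega Y,
\]
which is split, and is an isomorphism on $H_0$. Kill its kernel on homology by
successively adjoining free generators of dimension $\ge2$. The result is
$\Omega M$ for an $A_\infty$-coalgebra $M\in\Ch_2$ that contains $Y'\sqcup_CY$,
and it maps to $\Omega Y$ by a quasi-isomorphism. Hence $\Omega Y'\to\Omega M$
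and $\Omega Y\to\Omega M$ are quasi-isomorphisms. The natural isomorphism
$\mathrm{Tor}^{\Omega Y}(R,R)\cong R\oplus H_*(Y)$ shows that
$Y'\to M\leftarrow Y$ are weak equivalences under $C$.
\end{proof}

\begin{lem}\label{lem:cofibrant}
A quasi-isomorphism $\cQ'\to\cQ$ of cofibrant operads induces an equivalence
$\Loc_2(\cQ)\to\Loc_2(\cQ')$.
\end{lem}

\begin{proof}
By Ken Brown's lemma we may assume that it is a trivial cofibration. Let $C$ be
a $\cQ$-coalgebra and $C\to Y$ a cofibration of $\cQ'$-coalgebras. The morphism
$\coend(Y;C)\to\coend(C)$ is surjective. So the structure of $Y$ extends to a
$\cQ$-structure that restricts to the given one on $C$. Now apply
lemma~\ref{lem:approx}.
\end{proof}

We can now prove the rectification theorem:

\begin{thm}\label{thm:rect}
Let $R$ be any commutative ring, let $1\le n\le\infty$, and let $\cQ\to F_n\BE$
be a quasi-isomorphism with $\cQ$ cofibrant. Then restriction is an equivalence
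\[
\Loc_2(F_n\BE)\xrightarrow{\ \simeq\ }\Loc_2(\cQ).
\]
\end{thm}

\begin{proof}
For $\cQ=\cQ_n$ this follows from corollary~\ref{cor:pullback} and
lemma~\ref{lem:ass}. In general, lift $\cQ\to F_n\BE$ through the trivial
fibration $\cQ_n\to F_n\BE$, and use lemma~\ref{lem:cofibrant}.
\end{proof}

\subsection{Spaces at a prime}\label{sub:spaces}

Let $R=k$ be a field, let $\Ch$ consist of all chain-complexes, and let
$\mathbf D(k)$ be the derived $\infty$-category. We quote the following from
\cite[Theorems B and C]{PRY}. If $\cQ$ is a cofibrant model for the chains on an
$\infty$-operad $\mathscr O$, the natural functor
\begin{equation}\label{eq:PRY}
\Loc(\cQ)\to\mathrm{Alg}_{\mathscr O}(\mathbf D(k)^{\mathrm{op}})^{\mathrm{op}}
\end{equation}
is an equivalence. For $\cQ=\cQ_n$, the target is the $\infty$-category of
non-counital $E_n$-coalgebras. By \cite[Proposition 5.4.4.10]{Lurie}, the
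functor $C\mapsto k\oplus C$ identifies these with the coaugmented
$E_n$-coalgebras.

Call a coaugmented coalgebra \emph{simply connected} if its reduced homology
vanishes below dimension $2$.

\begin{cor}\label{cor:field}
For $1\le n\le\infty$, the functor $C\mapsto k\oplus C$ is an equivalence from
$\Loc_2(F_n\BE)$ to the $\infty$-category of simply connected coaugmented
$E_n$-coalgebras in $\mathbf D(k)$.
\end{cor}

\begin{proof}
By theorem~\ref{thm:rect} and \eqref{eq:PRY}, it suffices to identify
$\Loc_2(\cQ_n)$ with the full subcategory of $\Loc(\cQ_n)$ on the coalgebras
with homology in dimensions $\ge2$. That subcategory is closed under finite
colimits, so we can use lemma~\ref{lem:approx}.

Let $C\to Y_2$ be a cofibration, where $C\in\Ch_2$ and $Y_2$ has homology in
dimensions $\ge2$. Let $Y_1\subseteq Y_2$ be the subcomplex consisting of the
$2$-cycles and all chains of higher dimension. It contains $C$, and its
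inclusion is a weak equivalence. Factor $Y_1\sqcup_CY_2\to Y_2$, in
chain-complexes, as a cofibration into some $M$ followed by a weak equivalence.
Lemma~\ref{lem:transfer}, with $\cA$ the trivial operad, makes $Y_1$ a
$\cQ_n$-coalgebra that is equivalent to $Y_2$ under $C$.
\end{proof}

Suppose now that $k$ has characteristic $p$, with Frobenius $\varphi$. The
homology of an $E_\infty$-coalgebra has natural maps
$\mathfrak F\colon H_i\to\varphi^*H_i$, dual to the Steenrod operation $P^0$.
Following \cite{BB}, we call $H_i$ \emph{solvable} if it is spanned by the
vectors $v$ with $\mathfrak F(v)=1\otimes v$. A space is \emph{$p$-complete} if
it is local for $\F_p$-homology.

Let $k$ be separably closed. The two main theorems of \cite{BB} say:
\begin{enumerate}
\item The chain functor $k[-]$, from nilpotent $p$-complete spaces to
$E_\infty$-coalgebras in $\mathbf D(k)$, is fully faithful.
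\item The simply connected $p$-complete spaces correspond exactly to the
coalgebras with no negative homology, $H_0=k$, $H_1=0$, and $H_i$ solvable for
$i\ge2$.
\end{enumerate}

\begin{thm}\label{thm:padic}
Let $k$ be a separably closed field of characteristic $p$. The functor
$\rN(-;k)$ induces an equivalence from the $\infty$-category of pointed, simply
connected, $p$-complete spaces to the full subcategory of $\Loc_2(\BE)$ on the
coalgebras with solvable homology.
\end{thm}

\begin{rem*}
As in \cite{Quillen}, simply connected spaces are represented by simplicial sets
whose $1$-skeleton is a point. In concrete terms, every solvable strict
$\BE$-coalgebra in $\Ch_2$ is joined to the chains of a space by a zigzag of
strict quasi-isomorphisms, and the morphisms in the homotopy category are
exactly the homotopy classes of maps between $p$-completions.
\end{rem*}

\begin{proof}
The quoted theorems pass to pointed spaces and coaugmented coalgebras, by taking
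objects under the point and under $k$. In view of corollary~\ref{cor:field}, we
only have to check that \eqref{eq:PRY} carries $\rN$ to the reduced version of
$k[-]$.

Both are functors from all pointed spaces to non-counital $E_\infty$-coalgebras.
They preserve colimits, since colimits of coalgebras are detected in
$\mathbf D(k)$. Such a functor is determined by its value on $S^0$. In both
cases that value is $k$ in dimension $0$ with coproduct $1\mapsto1\otimes1$, and
an $E_\infty$-coalgebra concentrated in dimension $0$ is determined by its
coproduct.
\end{proof}

\section{Examples}\label{sec:examples}

We give two examples that mark the limits of these results.

\subsection{Dependence on the operad}

The first shows that $\BE$ cannot be replaced by an arbitrary $E_\infty$-operad,
even over $\Q$ and in arbitrarily high connectivity. As in \cite{Goerss}, the
invariant we use is a natural direct summand of a coalgebra.

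\begin{example}\label{ex:exotic}
Let $R=\Q$ and fix an even integer $c\ge2$. Let $\Lambda$ be the free graded
commutative algebra on $t$, of dimension $c$, and $u=\partial t$. Let
$\Lambda_w$ be the span of its monomials of length $w$, which is acyclic for
$w>0$. Multiplication in $\Lambda$ makes
\[
\cP(r)=\BE_0(r)\otimes\Lambda_{r-1}
\]
an operad. Define $\cV(1)=\Q$ and $\cV(r)=\BE(r)\times\cP(r)$ for $r\ge2$, with
componentwise composition.

Each $\cV(r)$ is non-negatively graded, of finite type, and free over $\Q S_r$.
The diagonals of $\BE$ and $\BE_0$ show that $\cV$ satisfies
condition~\ref{cond}. The projection $\cV\to\BE$ is a quasi-isomorphism.
\end{example}

\begin{prop}\label{prop:exotic}
There is a one-dimensional $\cV$-coalgebra, concentrated in dimension $c$, that
is not weakly equivalent to any coalgebra restricted from $\BE$.
\end{prop}

\begin{rem*}
So $\Loc_2(\BE)\to\Loc_2(\cV)$ is not an equivalence. A cofibrant resolution
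$\cQ$ of $\cV$ is also one of $\BE$. By theorem~\ref{thm:rect}, the functor
$\Loc_2(\cV)\to\Loc_2(\cQ)$ is not an equivalence either.
\end{rem*}

\begin{proof}
Let $C$ be a $\cV$-coalgebra. For $a\in\Lambda_w$ with $w\ge1$, write
$\Delta_a\colon C\to C^{\otimes(w+1)}$ for the action of
$\mathrm{id}\otimes a\in\cP(w+1)$. Given a cocycle $\xi\colon C_c\to\Q$, define
endomorphisms
\[
T=(\xi\otimes1)\Delta_t,\qquad T'=(\xi\otimes1)\Delta_u
\]
of $C$, of degrees $0$ and $-1$. Then
\[
\partial T-T\partial=\pm T',\qquad
TT'=(\xi\otimes\xi\otimes1)\Delta_{tu}=T'T.
\]
For $w\ge2$ we have
\[
T^w=(\xi^{\otimes w}\otimes1)\Delta_{t^w}
=\bigl((\xi^{\otimes w}\Delta_{t^{w-1}})\otimes1\bigr)\Delta_t.
\]
So the elements $T^wy$, $w\ge1$, lie in the span of the finitely many right-hand
factors of $\Delta_t(y)$. Hence $T$ is locally finite. It follows that $C$ is
the direct sum of a part on which $T$ is locally nilpotent and a part $C^\xi$ on
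which $T$ is invertible.

If $f$ is a polynomial and $f(T)y=0$, then
\[
f(T)^2\partial y=\partial f(T)^2y\mp2T'f'(T)f(T)y=0.
\]
So both summands are subcomplexes. A morphism $g\colon C\to D$ respects the
decompositions defined by $\xi g$ and $\xi$. If $g$ is a weak equivalence, so is
its summand $C^{\xi g}\to D^\xi$. Two cohomologous cocycles on $C$ are the
restrictions of one cocycle on $C\otimes I$. Hence $H_*(C^\xi)$ depends, up to
isomorphism, only on the class of $\xi$.

It follows that the existence of a cocycle $\xi$ with $H_*(C^\xi)\ne0$ is
invariant under weak equivalence. No such cocycle exists on a coalgebra
restricted from $\BE$, where $T=0$. Now let $C=\Q\cdot y$ with $y$ of dimension
$c$. For $r\ge2$, let each $\sigma\otimes t^{r-1}$ act by $y\mapsto y^{\otimes
r}$, and let $\BE(r)$ and the multiples of $u$ act by zero. This is a
$\cV$-coalgebra, and $C^\xi=C$ when $\xi(y)=1$.
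\end{proof}

\subsection{The integers}

Since strict coalgebras depend on the operad, one might hope that a better
operad would give an integral form of theorem~\ref{thm:padic}. It does not. The
extra morphisms between integral cochain algebras in \cite{Mandell2} come from
the Galois groups of the finite fields. We realize one of them by strict
coalgebras, using the field $\Q(\sqrt5)$.

\begin{thm}\label{thm:notfull}
Let $R=\Z$, and let $\cV$ be any operad that acts naturally on $\rN X$. Suppose
that the map $\cV(2)\to\Z$, given by the action on $\rN S^0$, is a
quasi-isomorphism. Then there is a morphism
\[
\rN S^2\to\rN(S^2\wedge\mathbb{RP}^\infty)
\]
in $\Loc_2(\cV)$ that is not homotopic to one induced by a map of spaces. This
remains so in $\Loc(\cV)$ for any $\Ch$ containing $\Ch_2$.
\end{thm}

\begin{rem*}
We do not assume condition~\ref{cond}, or that $\cV$ is $\Sigma$-cofibrant or
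bounded below. The theorem applies to the Eilenberg-Zilber operad of all natural
operations \cite{HS}.
\end{rem*}

In the proof, a \emph{simplicial coalgebra} means a simplicial object in
coassociative, cocommutative coalgebras without counit. An example is
$\widetilde\Z[X]=\Z[X]/\Z[*]$, whose normalization is $\rN X$.

The action of $\cV$ extends to the normalization $ND$ of any simplicial
coalgebra, as in \cite{HS}. Indeed, in dimension $m$ a natural operation is given
by an element $\sum c_\alpha\,\alpha_1\otimes\dots\otimes\alpha_r$ of
$N(\Delta^m)^{\otimes r}$. In Sweedler's notation, we let it act on $y\in D_m$
by
\[
y\mapsto\sum c_\alpha\,\alpha_1^*y_{(1)}\otimes\dots\otimes\alpha_r^*y_{(r)}.
\]
The identities required of an action reduce to identities in
$N(\Delta^m)^{\otimes r}$, where they hold.

By hypothesis, there is an equivariant chain-map $\BE(2)\to\cV(2)$ over $\Z$. It
defines a morphism $\mathcal F\to\cV$ from the free operad $\mathcal F$ on the
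complex $\BE(2)$, which is cofibrant. An $\mathcal F$-coalgebra has cup-$i$
products on its cochains. So its mod $2$ cohomology has the natural operation
$\mathrm{Sq}^0[a]=[a\cup_ma]$ in dimension $m\ge0$; see \cite{May}.

\begin{lem}\label{lem:sq}
For a simplicial coalgebra $D$, the operation $\mathrm{Sq}^0$ on $H^*(ND;\F_2)$
is induced by the Frobenius of the cosimplicial algebra $\Hom(D,\F_2)$.
\end{lem}

\begin{proof}
The group $N_m(\Delta^m)$ is generated by the top simplex $\iota$. So the
component of bidegree $(m,m)$ of the cup-$m$ coproduct of $\iota$ is
$c_m\,\iota\otimes\iota$ for an integer $c_m$. Thus $a\cup_ma=c_ma^2$ for every
$m$-cochain $a$. The integer $c_m$ is odd, because $\mathrm{Sq}^0$ is the
identity on the cohomology of the $m$-sphere.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:notfull}]
Let $O=\Z[x]/(x^2-x-1)$, and let $G=\Z/2$ act on it by $x\mapsto1-x$. Let $D$ be
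the simplicial coalgebra dual to the Amitsur complex of $O$, so that
\[
D_m=\Hom(O^{\otimes(m+1)},\Z).
\]
Since $\Z\to O$ is split injective, the counit $D\to\Z=\widetilde\Z[S^0]$ is a
quasi-isomorphism. Let $K=\widetilde\Z[BG]$, where the nerve $BG$ is our model
for $\mathbb{RP}^\infty$.

The discriminant of $O$ is $5$, so $\operatorname{Spec}O[1/5]$ is a $G$-torsor
over $\Z[1/5]$. Its \v Cech nerve therefore maps to $BG$. Dualizing the rings of
functions gives a morphism of simplicial coalgebras
\[
f\colon D\to K[1/5].
\]

We first replace $f$ by a morphism between degreewise free objects. The
subgroups $5^{-j}K$ are simplicial coalgebras, because
$\Delta(5^{-j}g)=5^j(5^{-j}g\otimes5^{-j}g)$ for a simplex $g$. The inclusions
between them are quasi-isomorphisms, because the reduced homology of $BG$ is
$2$-torsion. The $j$-skeleton of $D$ is a simplicial sub-coalgebra with finitely
many generators as a simplicial group. So $f$ maps it into $5^{-n_j}K$ for some
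increasing sequence $n_j\ge0$.

Let $D'$ and $K'$ be the mapping telescopes of the skeleta and of the
$5^{-n_j}K$, formed with the cylinder $-\otimes\Z[\Delta^1]$. They are degreewise
free, and we have a zigzag
\begin{equation}\label{eq:zigzag}
\widetilde\Z[S^0]\xleftarrow{\ \simeq\ }D'\xrightarrow{\ f'\ }K'
\xleftarrow{\ \simeq\ }K.
\end{equation}
The quasi-isomorphisms $D'\to D$ and $K'\to K[1/5]$ carry $f'$ to $f$.

Next we compute the Frobenius on the mod $2$ cohomology of the simplicial
mapping cone of $f'$. In each degree this cone is a direct sum of the coalgebra
$K'_m$ and copies of $D'_m$, so its Frobenius is induced by those of $K'$ and
$D'$. All the groups involved are torsion-free, so we may compute on the
algebraic mapping cone of
\[
f^*\colon\Hom(NK,\F_2)\to\Hom(ND,\F_2).
\]
A $1$-cocycle there is a pair $(\alpha,y)$, where $\alpha$ is a $1$-cocycle of
$BG$, $y\in O/2=\F_4$, and $f^*\alpha=y\otimes1+1\otimes y$.

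Let $\alpha$ be the nonzero homomorphism $G\to\F_2$. Then $f^*\alpha$ is the
idempotent of $\F_4\otimes\F_4\cong\F_4\times\F_4$ that vanishes on the diagonal
component and is $1$ on the other. This idempotent is $x\otimes1+1\otimes x$. So
$(\alpha,x)$ is a cocycle. The Frobenius sends it to
\[
(\alpha^2,x^2)=(\alpha,x)+(0,1).
\]
The class of $(0,1)$ is the image of $1\in H^0(ND;\F_2)$. It is nonzero, because
$H^0(NK;\F_2)=0$. So the Frobenius is not the identity.

Finally, tensor \eqref{eq:zigzag} degreewise with $\widetilde\Z[S^2]$, where
$S^2=\Delta^2/\partial\Delta^2$, and normalize. We get a zigzag of
$\cV$-coalgebras in $\Ch_2$, which represents a morphism
$\rN S^2\to\rN(S^2\wedge BG)$. The cofiber of its image in $\Loc(\mathcal F)$ is
the normalization of the doubly suspended cone of $f'$. By lemma~\ref{lem:sq},
$\mathrm{Sq}^0$ is not the identity on its cohomology. For a morphism induced by
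a map of spaces, the cofiber is the chain coalgebra of a space, and
$\mathrm{Sq}^0$ is the identity.
\end{proof}

\begin{rem*}
This is consistent with the full embedding of \cite{Stelzer}, which admits only
coalgebras whose pure simple sub-coalgebras have rank one. The dual of $O$ is
not of this kind.
\end{rem*}

\appendix

\section{Localizations of categories}\label{sec:cat}

A \emph{category of cofibrant objects} is the dual of a category of fibrant
objects in the sense of Brown \cite{Brown}. It has an initial object, and
classes of cofibrations and weak equivalences that contain the isomorphisms and
are closed under composition. Weak equivalences have the two-out-of-three
property. Cofibrations have pushouts along all morphisms, and cofibrations and
trivial cofibrations are stable under pushout. Every object is cofibrant and has
a cylinder. It follows that every morphism is a cofibration followed by a weak
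equivalence.

The first two of the following statements are dual to results in
\cite[\S\S~7.5--7.6]{Cisinski}, and the third is from \cite{Brown}.

\begin{thm}\label{thm:cisinski}
Let $\mathcal M$ be a category of cofibrant objects, and let
$\gamma\colon\mathcal M\to L\mathcal M$ be its $\infty$-categorical localization
at the weak equivalences.
\begin{enumerate}
\item $L\mathcal M$ has finite colimits, and $\gamma$ preserves the initial
object and pushouts along cofibrations. A functor between categories of
cofibrant objects that preserves these colimits, cofibrations and weak
equivalences induces a functor that preserves finite colimits.
\item For each object $C$, the cofibrations with source $C$ form a category of
cofibrant objects whose localization is $(L\mathcal M)_{\gamma C/}$.
\item Every morphism $Y_1\to Y_2$ in the homotopy category of $\mathcal M$ is
represented by a diagram $Y_1\to M\leftarrow Y_2$ whose second arrow is a weak
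equivalence.
\end{enumerate}
\end{thm}

The next lemma is a form of the approximation theorem of Waldhausen and
Cisinski; see \cite[\S~7.6]{Cisinski}. We include the short proof.

\begin{lem}\label{lem:approx}
Let $\Phi\colon\mathscr X\to\mathscr Y$ be a functor between $\infty$-categories
with finite colimits. Suppose that $\Phi$ preserves finite colimits and reflects
equivalences, and that $\mathscr X_{x/}\to\mathscr Y_{\Phi x/}$ is essentially
surjective for every object $x$. Then $\Phi$ is an equivalence.
\end{lem}

\begin{proof}
Taking $x$ initial shows that $\Phi$ is essentially surjective.

Let $m\ge0$. Suppose given a map $S^{m-1}\to\Map(x,y)$, and an extension over
the disc $D^m$ of its image in $\Map(\Phi x,\Phi y)$. Form the pushout
\[
w=y\sqcup_{S^{m-1}\otimes x}(D^m\otimes x).
\]
Extensions of the given map over $D^m$ correspond to retractions of $y\to w$,
and similarly after applying $\Phi$. So we have a retraction $\Phi w\to\Phi y$.
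By hypothesis it is equivalent, under $\Phi w$, to the image of a morphism
$w\to z$. The composite $y\to w\to z$ is an equivalence, because its image is
one. Hence $w\to z\simeq y$ is a retraction that lifts the given one up to
homotopy. This shows that $\Map(x,y)\to\Map(\Phi x,\Phi y)$ is a weak homotopy
equivalence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} M.~H. Albert and M.~D. Atkinson, \emph{Simple permutations and
pattern restricted permutations}, Discrete Math. \textbf{300} (2005), 1--15.

\bibitem{BB} T.~Bachmann and R.~Burklund, \emph{$\mathbb E_\infty$-coalgebras
and $p$-adic homotopy theory}, arXiv:2402.15850.

\bibitem{BF} C.~Berger and B.~Fresse, \emph{Combinatorial operad actions on
cochains}, Math. Proc. Cambridge Philos. Soc. \textbf{137} (2004), 135--174.

\bibitem{BM} C.~Berger and I.~Moerdijk, \emph{Axiomatic homotopy theory for
operads}, Comment. Math. Helv. \textbf{78} (2003), 805--831.

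\bibitem{Brown} K.~S. Brown, \emph{Abstract homotopy theory and generalized
sheaf cohomology}, Trans. Amer. Math. Soc. \textbf{186} (1973), 419--458.

\bibitem{Cisinski} D.-C. Cisinski, \emph{Higher categories and homotopical
algebra}, Cambridge University Press, 2019.

\bibitem{Dotsenko} V.~Dotsenko, \emph{Freeness theorems for operads via
Gr\"obner bases}, arXiv:0907.4958.

\bibitem{Goerss} P.~G. Goerss, \emph{Simplicial chains over a field and
$p$-local homotopy theory}, Math. Z. \textbf{220} (1995), 523--544.

\bibitem{Hinich} V.~Hinich, \emph{Homological algebra of homotopy algebras},
Comm. Algebra \textbf{25} (1997), 3291--3323; erratum, arXiv:math/0309453.

\bibitem{HS} V.~Hinich and V.~Schechtman, \emph{On homotopy limit of homotopy
algebras}, Lecture Notes in Math. \textbf{1289}, Springer, 1987, 240--264.

\bibitem{HMS} D.~Husemoller, J.~C. Moore and J.~Stasheff, \emph{Differential
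homological algebra and homogeneous spaces}, J. Pure Appl. Algebra \textbf{5}
(1974), 113--185.

\bibitem{LL} B.~Le~Grignou and D.~Lejay, \emph{Homotopy theory of linear
coalgebras}, arXiv:1803.01376.

\bibitem{Lurie} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{Mandell1} M.~A. Mandell, \emph{$E_\infty$ algebras and $p$-adic
homotopy theory}, Topology \textbf{40} (2001), 43--94.

\bibitem{Mandell2} M.~A. Mandell, \emph{Cochains and homotopy type}, Publ. Math.
Inst. Hautes \'Etudes Sci. \textbf{103} (2006), 213--246.

\bibitem{May} J.~P. May, \emph{A general algebraic approach to Steenrod
operations}, Lecture Notes in Math. \textbf{168}, Springer, 1970, 153--231.

\bibitem{PRY} D.~Petersen, V.~Roca i Lucio and S.~Yalin, \emph{Point-set models
for homotopy coherent coalgebras}, arXiv:2601.03101.

\bibitem{Quillen} D.~Quillen, \emph{Rational homotopy theory}, Ann. of Math. (2)
\textbf{90} (1969), 205--295.

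\bibitem{Radford} D.~E. Radford, \emph{A natural ring basis for the shuffle
algebra and an application to group schemes}, J. Algebra \textbf{58} (1979),
432--454.

\bibitem{Reutenauer} C.~Reutenauer, \emph{Free Lie algebras}, Oxford University
Press, 1993.

\bibitem{Smith} J.~R. Smith, \emph{Model-categories of coalgebras over operads},
Theory Appl. Categ. \textbf{25} (2011), 189--246; first posted on arXiv in May
2003.

\bibitem{Stelzer} M.~Stelzer, \emph{Pointed integral coalgebras and $R$-local
homotopy theory}, arXiv:2604.00713.

\end{thebibliography}

\end{document}
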